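\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,tikz}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\K}{\mathbb{K}}\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CB}{\mathcal{B}}\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CI}{\mathcal{I}}\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CP}{\mathcal{P}}\newcommand{\CQ}{\mathcal{Q}}\newcommand{\CS}{\mathcal{S}}
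\newcommand{\CT}{\mathcal{T}}\newcommand{\CV}{\mathcal{V}}
\newcommand{\BB}{\mathbf{B}}\newcommand{\hb}{\mathfrak{h}}\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\renewcommand{\hat}{\widehat}

\begin{document}

\title{On the sum-product conjecture for Hilbert cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal A$ be a translate of the set of subset sums of finitely many non-zero complex numbers. We show that $|\mathcal{AB}|\gg_\varepsilon(|\mathcal A||\mathcal B|)^{1-\varepsilon}$ for every finite set $\mathcal B$ of non-zero complex numbers. Thus the sum-product conjecture of Erd\H os and Szemer\'edi, although false for general sets of reals, holds for all real and complex Hilbert cubes and generalized arithmetic progressions, uniformly in their dimension. As a corollary, we obtain a `few sums, many products' theorem in which one of the two summands may have bounded size.
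\end{abstract}

\maketitle

\section{Introduction}

Let $\CA$ be a finite set of complex numbers. We would like to know how much additive structure $\CA$ must have before its product set $\CA\CA=\{aa':a,a'\in\CA\}$ is forced to be almost as large as possible, in the sense that
\begin{equation}\label{eq:goal}
|\CA\CA|\gg_\eps|\CA|^{2-\eps}\qquad\text{for every }\eps>0.
\end{equation}
The sum-product conjecture of Erd\H os and Szemer\'edi \cite{ES} predicts that any power saving $|\CA+\CA|\le|\CA|^{2-\delta}$ is enough. For real numbers this was recently disproved by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}, using number fields of large degree. Jia and Shen \cite{JS} have since shown that the optimal exponent in the lower bound for $\max\{|\CA+\CA|,|\CA\CA|\}$ over $\R$ lies between $1.338$ and $1.898$.

It is then natural to ask whether the conjecture survives for the standard examples of additively structured sets. A \emph{Hilbert cube} is a set of the form
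\[
\CA=\{f_0+\omega_1f_1+\dots+\omega_nf_n:\ \omega_1,\dots,\omega_n\in\{0,1\}\},
\]
where $n\ge1$, $f_0\in\C$ and $f_1,\dots,f_n\in\C\setminus\{0\}$. We allow the $f_i$ to repeat, so every generalized arithmetic progression with at least two elements is a Hilbert cube. When the $2^n$ sums are distinct we have $|\CA+\CA|\le3^n=|\CA|^{1.58\ldots}$, and the conjecture predicts \eqref{eq:goal}. Our main result confirms this for all cubes.

\begin{thm}\label{thm:cubes}
Let $\eps\in(0,1)$, let $\CA\subset\C$ be a Hilbert cube, and let $\CB\subset\C\setminus\{0\}$ be finite. Then
\[
|\CA\CB|\gg_\eps(|\CA||\CB|)^{1-\eps}.
\]
In particular \eqref{eq:goal} holds, and the $k$-fold product set of $\CA$ has size $\gg_{k,\eps}|\CA|^{k-\eps}$.
\end{thm}

The implied constants depend neither on $n$ nor on the $f_i$. In fact the proof uses only a bounded number of the $f_i$, and the rest of the cube can be replaced by an arbitrary set.

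\begin{thm}\label{thm:main}
For every $\eps\in(0,1)$ there is an integer $d\ge1$ with the following property. Let $f_1,\dots,f_d\in\C\setminus\{0\}$ and $\CQ=\{0,f_1\}+\dots+\{0,f_d\}$. Then for all finite sets $\CP\subset\C$ and $\CB\subset\C\setminus\{0\}$ we have
\[
|(\CP+\CQ)\CB|\gg_\eps(|\CP+\CQ||\CB|)^{1-\eps}.
\]
\end{thm}

Consequently, a set has many products as soon as it is roughly invariant under addition of some other set, which may be far smaller.

\begin{cor}\label{cor:unbalanced}
For every $\eps\in(0,1)$ there is a constant $C$ with the following property. Let $\CA,\CD\subset\C$ be finite sets and $K\ge1$, and suppose that $|\CA+\CD|\le K|\CA|$ and $|\CD|\ge(2K)^C$. Then
\[
|\CA\CB|\gg_\eps K^{-C}(|\CA||\CB|)^{1-\eps}
\]
for every finite set $\CB\subset\C\setminus\{0\}$.
\end{cor}

Earlier work reaches the exponent $2$ when the sumset is very small. Chang \cite{Chang} proved \eqref{eq:goal} for complex generalized arithmetic progressions of bounded dimension. Elekes and Ruzsa \cite{ER} showed that $|\CA+\CA|^4|\CA\CA|\gg|\CA|^6/\log|\CA|$ for real sets, and Solymosi \cite{Solymosi} improved this to
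\[
|\CA+\CA|^2|\CA\CA|\gg|\CA|^4/\log|\CA|,
\]
a bound that Konyagin and Rudnev \cite{KR} extended to $\C$. These inequalities give \eqref{eq:goal} when $|\CA+\CA|=|\CA|^{1+o(1)}$, but they are trivial for a cube with $3^n$ sums. Product sets of cubes of arbitrary dimension were studied by Shkredov \cite{Shkredov}, who obtained the exponent $100/79-\eps$ over $\R$. For other sum-product estimates involving sets of very different sizes, see \cite{Shkredov2}.

Our argument examines one place of a number field at a time. The use of successive primes in the sum-product problem goes back to Chang \cite{Chang2} and to Bourgain and Chang \cite{BC}. Closest to our method is the recent work of Zhang, Zeng and Wang \cite{ZZW}, who treat sumsets of multiplicatively structured subsets of a fixed number field. They use entropy, together with randomly translated grids at the infinite places, to recover the local sizes of two numbers from their sum. We too recover local sizes in this sense, but we start from additive structure, and all our estimates are uniform in the field.

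Theorem \ref{thm:cubes} and Corollary \ref{cor:unbalanced} are deduced from Theorem \ref{thm:main} in Section \ref{sec:deduce}. Section \ref{sec:outline} sketches the proof of Theorem \ref{thm:main}, and Section \ref{sec:structure} describes how the remaining sections fit together.

\subsection*{Notation}
Calligraphic letters denote finite sets, $|\CA|$ is the cardinality of $\CA$, and $[d]=\{1,\dots,d\}$. The letter $p$ is reserved for primes. Given a family $(y_v)$, we write $y_\CS=(y_v)_{v\in\CS}$, and $y_{<v}=(y_{v'})_{v'<v}$ when the index set is ordered.

We write $H$ for Shannon entropy, with natural logarithms, and $\hb(t)=-t\log t-(1-t)\log(1-t)$. The statements $f\ll g$ and $f=O(g)$ mean that $|f|\le Cg$, where $C$ depends only on the parameters shown as subscripts.

\section{Deduction of Theorem \ref{thm:cubes} and Corollary \ref{cor:unbalanced} from Theorem \ref{thm:main}}\label{sec:deduce}

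Let $d$ be the integer that Theorem \ref{thm:main} associates with $\eps$.

\begin{proof}[Proof of Theorem \ref{thm:cubes}]
If $n\ge d$, then $\CA$ has the form $\CP+\CQ$ and Theorem \ref{thm:main} applies. If $n<d$, then $|\CA|<2^d$, and it is enough to note that $|\CA\CB|\ge|\CB|$ because $\CA$ has a non-zero element. The bound for $k$-fold products follows by induction, with $\CB$ the set of non-zero $(k-1)$-fold products.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unbalanced}]
We take $C=2^d$ and follow the usual proof of Szemer\'edi's cube lemma. Set $\CA_0=\CA$, which we may assume is non-empty. Suppose that $i<d$ and that we have found $\CA_i\subseteq\CA$ for which $K_i:=K|\CA|/|\CA_i|$ satisfies $2K_i\le(2K)^{2^i}$. Since $|\CA_i+\CD|\le K_i|\CA_i|$, the Cauchy--Schwarz inequality gives
\[
\sum_{t,t'\in\CD}|(\CA_i+t)\cap(\CA_i+t')|\ge\frac{|\CA_i||\CD|^2}{K_i}.
\]
The terms with $t=t'$ contribute at most half of the right hand side, as $|\CD|\ge2K_i$. So there is some $f_{i+1}\ne0$ such that $\CA_{i+1}:=\CA_i\cap(\CA_i-f_{i+1})$ has at least $|\CA_i|/(2K_i)$ elements. Then $2K_{i+1}\le(2K_i)^2$, and we can continue. After $d$ steps we have $\CA_d+\CQ\subseteq\CA$ and $|\CA_d|\ge(2K)^{-C}|\CA|$, and we apply Theorem \ref{thm:main} with $\CP=\CA_d$.
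\end{proof}

\section{Outline of the proof of Theorem \ref{thm:main}}\label{sec:outline}

Choose $x\in\CP$ and $z\in\CB$ independently and uniformly. We aim to find $f\in\CQ$ such that the product $(x+f)z$ determines $z$, up to an amount of entropy that is small compared with $h=\log(|\CP||\CB|)$. As $f$ varies, the products $xz+fz$ run along a line with step $z$. So we must recover the step of a random line from one of its points.

Consider first the model case in which all the numbers are integers and $\CQ=\{0,1,\dots,d\}$. Let $p>d$, and let us try to decide whether $p\mid z$. If $p\mid z$, then the whole line lies in one residue class modulo $p$. If $p\nmid z$, then its points lie in $d+1$ different classes. Suppose that the class occupied by a line of the first kind has bounded entropy. Then it usually belongs to a short list, most points on a line of the second kind avoid this list, and one point reveals whether $p\mid z$. If instead the class has large entropy, we condition on it. This is legitimate because the class can be read from every point of the line, and it can happen for only a few primes because the total entropy is $h$.

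In this way we can predict the valuation of $z$ at any one prime, with a small probability of error. That is sufficient for a set of $O(h)$ primes, and we choose this set so that all other valuations of $z$ are nearly deterministic. Their rare deviations can still carry a lot of entropy. However, $x$ is independent of $z$, and so these deviations are mostly visible in the product.

Two further difficulties arise in general. The first is that the $f_i$ may have very different valuations, so that the cube does not spread out at any single $p$-adic scale. We therefore split the $f_i$ at random into blocks of rapidly increasing size. This gives a chain of subcubes, each with its own scale at each prime. By the pigeonhole principle there are two consecutive subcubes whose scales carry nearly the same information about the line. We may then condition at the finer scale, while using the larger subcube to spread out the points.

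The second difficulty is that we work in a number field whose degree may be huge. At the infinite places, and at those above small primes, we can predict $|z|_v$ only up to a bounded factor. Hence we determine $z$ only up to a factor of bounded height, and there may be very many such factors. To finish, we walk from line to line, each time crossing at a point that corresponds to a different element of $\CQ$. When the heights are bounded, the product formula shows that the two ends of the walk determine all of it. A long walk thus has entropy at most $h$ given its start, so each crossing offers little choice.

\section{Structure of the paper}\label{sec:structure}

In Section \ref{sec:prelim} we pass to a number field and restate Theorem \ref{thm:main} as an entropy bound, Proposition \ref{prop:entropy}. In Section \ref{sec:reduction} we reduce this to Propositions \ref{prop:sizes}--\ref{prop:height}, which correspond to the prediction of valuations, the rare deviations and the final walk. Section \ref{sec:prep} contains two lemmas on random subset sums. Proposition \ref{prop:sizes} is the main step, and it occupies Sections \ref{sec:few} and \ref{sec:sizes}. The other two propositions are proved in Sections \ref{sec:rare} and \ref{sec:height}. The logical dependencies are shown below.

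\begin{center}
\begin{tikzpicture}[every node/.style={draw,rounded corners,font=\footnotesize},>=stealth]
\node (a) at (0,0) {Lemmas \ref{lem:LO}, \ref{lem:blocks}};
\node (b) at (0,2) {Lemmas \ref{lem:few}, \ref{lem:predict}};
\node (c) at (1.7,1) {Lemma \ref{lem:round}};
\node (p1) at (5,2) {Proposition \ref{prop:sizes}};
\node (p2) at (5,1) {Proposition \ref{prop:rare}};
\node (p3) at (5,0) {Proposition \ref{prop:height}};
\node (e) at (8.4,1) {Proposition \ref{prop:entropy}};
\node (t) at (11.6,1) {Theorem \ref{thm:main}};
\draw[->] (a)--(b);\draw[->] (a)--(p3);\draw[->] (b)--(p1);\draw[->] (c)--(p2);
\draw[->] (p1)--(e);\draw[->] (p2)--(e);\draw[->] (p3)--(e);\draw[->] (e)--(t);
\end{tikzpicture}
\end{center}

\section{Preliminaries}\label{sec:prelim}

We use the chain rule and the other basic properties of entropy without comment; see \cite[Chapter 2]{CT}. The \emph{surprisal} of $Y$ given $W$ is the random variable $-\log\PP(Y=y\mid W=w)$, evaluated at $(y,w)=(Y,W)$. Its mean is $H(Y\mid W)$. We also need two standard inequalities. \emph{Gibbs' inequality} states that
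\[
H(Y\mid W)\le\E\log\frac1{\pi(Y\mid W)}\qquad\text{if $\pi\ge0$ and $\sum_y\pi(y\mid w)\le1$ for all $w$.}
\]
\emph{Fano's inequality} states that $H(Y\mid W)\le\hb(t)+t\log n$ if $Y$ has at most $n$ possible values given $W$, and equals a function of $W$ outside an event of probability at most $t\le1/2$.

Let $\K$ be a number field. For each place $v$ of $\K$, let $|\cdot|_v$ be the absolute value that extends the standard real or $p$-adic one on $\Q$, and let $w_v=[\K_v:\Q_v]/[\K:\Q]$. The weights $w_v$ of the places above any given place of $\Q$ sum to $1$, and the product formula reads
\[
\sum_vw_v\log|a|_v=0\qquad(a\in\K^\times).
\]
When working at a place $v\mid\infty$, we regard $\K$ as a subfield of $\C=\R^2$ by a corresponding embedding.

From now on $f_1,\dots,f_d$ are elements of $\K^\times$. For $\omega\in\{0,1\}^d$ we put $f_\omega=\sum_i\omega_if_i$, and $\E_\omega$ denotes the average over all such $\omega$. \emph{No constant below depends on $\K$ or on the $f_i$.}

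\begin{dfn}[Random line]
A \emph{random line} is a random variable $\ell=(u,z)$ taking finitely many values in $\K\times\K^\times$. Its \emph{points} are $U_\omega=u+f_\omega z$ for $\omega\in\{0,1\}^d$.
\end{dfn}

\begin{rem}\label{rem:larger}
We shall prove several bounds for $\E_\omega H(Y\mid U_\omega)$ in terms of $H(\ell)$, where $Y$ is either $\ell$ or a function of $z$, and where the hypotheses and the choice of function involve only the law of $z$. If such a bound holds for one value of $d$, then it holds for all larger values. Indeed, we may fix the additional coordinates of $\omega$ and absorb their contribution into $u$, which changes neither $z$ nor $H(\ell)$.
\end{rem}

\begin{prop}[Entropy bound]\label{prop:entropy}
For every $\eps\in(0,1)$ there is an integer $d$ with the following property. Let $\CP\subset\K$ and $\CB\subset\K^\times$ be finite and non-empty, with $-f_\omega\notin\CP$ for all $\omega$. Let $x\in\CP$ and $z\in\CB$ be independent and uniform, and let $\ell=(xz,z)$. Then
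\[
\E_\omega H(\ell\mid U_\omega)\le\eps\log(|\CP||\CB|)+\log2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:entropy}]
We may assume that $\CP$ and $\CB$ are non-empty. Let $\CT$ be the union of $\{0,f_1,\dots,f_d\}$, $\CP+\CQ$, $\CB$ and $(\CP+\CQ)\CB$. Consider the $\Q$-algebra generated by $\CT$ and by the inverses of the non-zero elements of $\CT-\CT$. By the Nullstellensatz, its quotient by a maximal ideal is a number field $\K$. The quotient map is injective on $\CT$, so we may assume that $\CT\subset\K$.

If $|\CP|\le2^{d+1}$, the theorem follows from the bound $|(\CP+\CQ)\CB|\ge|\CB|$. Otherwise $\CP'=\CP\setminus(-\CQ)$ has at least $2^{-d-1}|\CP+\CQ|$ elements. We apply Proposition \ref{prop:entropy} to $\CP'$ and $\CB$. Since $H(\ell)=\log(|\CP'||\CB|)$ and $U_\omega=(x+f_\omega)z$, there is an $\omega$ for which
\[
\log|(\CP+\CQ)\CB|\ge H(U_\omega)=H(\ell)-H(\ell\mid U_\omega)\ge(1-\eps)\log(|\CP'||\CB|)-\log2.\qedhere
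\]
\end{proof}

\section{Reduction of Proposition \ref{prop:entropy} to three propositions}\label{sec:reduction}

\begin{prop}[Recovering the local sizes of the step]\label{prop:sizes}
For every $\eps\in(0,1)$ there are $d$ and $C$ with the following property. Let $\ell=(u,z)$ be a random line and $\CV$ a finite non-empty set of places. Then there are numbers $\rho_v>0$ and real functions $y_v=y_v(z)$ for $v\in\CV$, determined by $\eps$, $\CV$ and the law of $z$, such that
\[
\big|\log|z|_v-y_v\big|\le\rho_v,\qquad\sum_{v\in\CV}w_v\rho_v\le C,
\]
and
\[
\E_\omega H(y_\CS\mid U_\omega)\le\eps\big(H(\ell)+|\CS|\big)\qquad\text{for all }\CS\subseteq\CV.
\]
\end{prop}

\begin{prop}[Rare deviations are visible in a sum]\label{prop:rare}
For every $\eps\in(0,1)$ there are $\eta\in(0,1)$ and $C$ with the following property. Let $\CV$ be a finite set, and let $X,Y,Z$ be random variables taking finitely many values, with $X,Z\in\R^\CV$ and with $X$ independent of $(Y,Z)$. Suppose that for each $v\in\CV$ there is a function $m_v$ with
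\[
\PP\big(|Z_v-m_v(Y)|>1\big)\le\eta.
\]
Then there is a function $\hat Z\in\R^\CV$ of $(Y,Z)$, whose definition does not involve $X$, such that $\E|Z_v-\hat Z_v|\le C$ for all $v\in\CV$ and
\[
H(\hat Z\mid X+Z,Y)\le\eps\big(H(X)+H(Z)\big).
\]
\end{prop}

\begin{prop}[Steps of bounded relative height]\label{prop:height}
For every $\eps\in(0,1)$ and $C>0$ there is an integer $d$ with the following property. Let $\ell=(u,z)$ be a random line such that $\sum_vw_v\big|\log|a/a'|_v\big|\le C$ for any two possible values $a,a'$ of $z$. Then
\[
\E_\omega H(\ell\mid U_\omega)\le\eps H(\ell).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:entropy} assuming Propositions \ref{prop:sizes}--\ref{prop:height}]
Let $\eta$ and $C_1$ be given by Proposition \ref{prop:rare}. Let $C_2$ be given by Proposition \ref{prop:sizes} with $\eps\eta$ in place of $\eps$. By Remark \ref{rem:larger}, we can choose $d$ that is admissible both there and in Proposition \ref{prop:height} with parameters $\eps$ and $2C_1C_2/\eps$. Put $h=H(\ell)=H(x)+H(z)=\log(|\CP||\CB|)$.

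Let $\CV$ be a finite non-empty set of places outside which all elements of $\CB$ have absolute value $1$, and take $y_v$ and $\rho_v$ from Proposition \ref{prop:sizes}. Choose $\CS\subseteq\CV$ so as to maximize $H(y_\CS)-\eta|\CS|$. Comparison with the empty set shows that $|\CS|\le h/\eta$, whence
\begin{equation}\label{eq:first}
\E_\omega H(y_\CS\mid U_\omega)\le2\eps h.
\end{equation}
Comparison with $\CS\cup\{v\}$ shows that $H(y_v\mid y_\CS)\le\eta$ for every $v\in\CV$. A distribution whose largest atom has mass $1-t$ has entropy at least $t$. Therefore $y_v$ equals its most likely value given $y_\CS$ with probability at least $1-\eta$.

For each $\omega$ we may now apply Proposition \ref{prop:rare} with
\[
X_v=\frac{\log|x+f_\omega|_v}{\rho_v},\qquad Y=y_\CS,\qquad Z_v=\frac{\log|z|_v}{\rho_v}.
\]
The resulting $\hat Z$ is a function of $z$ that does not depend on $\omega$. Since $U_\omega$ determines $X+Z$, we have
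\begin{equation}\label{eq:second}
H(\hat Z\mid U_\omega,y_\CS)\le\eps h.
\end{equation}

Let $F$ be the event that $\sum_{v\in\CV}w_v\rho_v|Z_v-\hat Z_v|>C_1C_2/\eps$. Markov's inequality gives $\PP(F)\le\eps$. Put $\Lambda=(y_\CS,\hat Z,\un_F)$. If we condition on a value of $\Lambda$ for which $F$ fails, then Proposition \ref{prop:height} applies to the conditional law of $\ell$. Every conditional law of $\ell$ has entropy at most $h$, because $\ell$ takes only $e^h$ values. Hence $\E_\omega H(\ell\mid U_\omega,\Lambda)\le2\eps h$. Adding \eqref{eq:first} and \eqref{eq:second}, we obtain
\[
\E_\omega H(\ell\mid U_\omega)\le5\eps h+\log2,
\]
and the result follows on replacing $\eps$ by $\eps/5$.
\end{proof}

It remains to prove Propositions \ref{prop:sizes}--\ref{prop:height}.

\section{Preparatory lemmas on subset sums}\label{sec:prep}

The first lemma is of Littlewood--Offord type. Its second part uses a Fourier argument in the manner of Hal\'asz \cite{Halasz}.

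\begin{lem}[Anti-concentration]\label{lem:LO}
Let $v$ be a place, let $r>0$, and let $g_1,\dots,g_n\in\K$ satisfy $|g_i|_v\ge r$. Let $\Sigma=y+\sum_i\omega_ig_i$, where $y\in\K$ and $\omega\in\{0,1\}^n$ is uniform.
\begin{enumerate}
\item[(a)] If $v\mid\infty$ and $T\ge1$, then $\PP(|\Sigma|_v\le Tr)\ll Tn^{-1/2}$.
\item[(b)] If $0<\kappa<1$, then $\PP(|\Sigma|_v\le\kappa r)\ll\kappa+n^{-1/2}$.
\item[(c)] If $v\mid p$, then $\PP(|\Sigma|_v<r)\ll p^{-1}+n^{-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v\mid\infty$. At least half of the $g_i$ have real part of modulus at least $r/2$, or the same is true of the imaginary parts. Erd\H os \cite{Erdos} proved that a random subset sum of $k$ real numbers of modulus at least $1$ lies in a given unit interval with probability $O(k^{-1/2})$. This gives (a), and also (b) for such $v$.

Now let $v\mid p$. The $g_i$ generate a finite $p$-group in $\K/\{a:|a|_v\le\kappa r\}$, and the order $q_i$ of $g_i$ is at least $\max\{p,1/\kappa\}$. Averaging over the characters $\chi$ of this group and using H\"older's inequality, we find that
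\[
\PP(|\Sigma|_v\le\kappa r)\le\E_\chi\prod_{i=1}^n\frac{|1+\chi(g_i)|}2\le\max_i\frac1{q_i}\sum_{a=1}^{q_i}\Big|\cos\frac{\pi a}{q_i}\Big|^n\ll\min\{p^{-1},\kappa\}+n^{-1/2}.
\]
This proves (b), and (c) follows by letting $\kappa\to1$.
\end{proof}

Given positive integers $d_0,\dots,d_L$ with sum $d$, a \emph{random block system} is a uniformly random partition $[d]=\CE_0\sqcup\dots\sqcup\CE_L$ with $|\CE_j|=d_j$. We then write
\[
D_j=d_0+\dots+d_j,\qquad r_{j,v}=\max\{|f_i|_v:i\in\CE_0\cup\dots\cup\CE_j\}.
\]

\begin{lem}[Each block dominates the earlier ones]\label{lem:blocks}
Let $L\in\N$, $\xi\in(0,1)$ and $n:\N\to\N$. There are $d_0,\dots,d_L$ such that, for each place $v$ and each $1\le j\le L$, the following holds with probability at least $1-\xi$: the block $\CE_j$ contains $n(D_{j-1})$ indices $i$ with $|f_i|_v\ge r_{j-1,v}$.
\end{lem}

\begin{proof}
Take $d_0=1$ and $d_j\ge n(D_{j-1})D_{j-1}/\xi$. Condition on the set $\CE_0\cup\dots\cup\CE_j$, and select from it $n(D_{j-1})$ indices with $|f_i|_v$ as large as possible. Each of them lies outside $\CE_j$ with probability $D_{j-1}/D_j$, so the union bound gives the claim.
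\end{proof}

\section{Recovering the size of the step at few places}\label{sec:few}

\begin{dfn}[Sizes]
Given a threshold $p_1\ge2$, we call a place \emph{small} if it is infinite or lies above a prime $p\le p_1$, and \emph{large} otherwise. The \emph{size} of $z$ at $v$ is
\[
s_v=\begin{cases}e^{\lceil\log|z|_v\rceil}&\text{if $v$ is small,}\\|z|_v&\text{if $v$ is large.}\end{cases}
\]
\end{dfn}

The next lemma recovers the sizes at a bounded cost per place, however widely they vary.

\begin{lem}[Bounded cost per place]\label{lem:few}
For every $\eps\in(0,1)$ there are $d$, $p_0$ and $C\ge1$ such that, for every threshold $p_1\ge p_0$, every random line $\ell$ and every finite set of places $\CI$, we have
\[
\E_\omega H(s_\CI\mid U_\omega)\le\eps H(\ell)+C|\CI|.
\]
\end{lem}

\begin{proof}
Let $\kappa\in(0,1/100)$ be small and $n$ large in terms of $\eps$, and put $p_0=1/\kappa$ and $d=2n^2$. The sizes for the threshold $p_0$ determine those for any larger threshold, so we may take $p_1=p_0$. We order $\CI$ arbitrarily.

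\medskip\noindent\textit{Step 1: Data attached to the faces of the cube.}
Let $\emptyset\ne\CJ\subseteq[d]$ and $r_{\CJ,v}=\max_{i\in\CJ}|f_i|_v$. The \emph{$\CJ$-face} of $\omega$ is the set of $\omega'$ that agree with $\omega$ outside $\CJ$. By a cell of scale $\varrho$ we mean a closed ball of radius $\varrho$ if $v$ is finite, and a half-open square of the grid $\varrho\Z^2$ if $v$ is infinite. Let $B_{\CJ,v}$ consist of $s_v$ and the cell of scale $r_{\CJ,v}s_v$ that contains
\[
u+z\sum_{i\notin\CJ}\omega_if_i.
\]
This depends only on $\ell$ and on the $\CJ$-face of $\omega$. Given $U_\omega$ and $s_v$, it has $O_\eps(1)$ possible values. So if $W_v=(B_{\CJ,v'})_{\CJ,\,v'<v}$, then
\begin{equation}\label{eq:few-chain}
H(s_\CI\mid U_\omega)\le\sum_{v\in\CI}H(s_v\mid U_\omega,W_v)+O_\eps(|\CI|).
\end{equation}

Fix $v\in\CI$ and write $r_\CJ=r_{\CJ,v}$. Let $m_\CJ(y,\varrho)$ be the probability, conditional on $(B_{\CJ,v'})_{v'<v}$, that all points of the line indexed by the $\CJ$-face of $\omega$ lie within distance $\varrho$ of $y$ at $v$. For a fixed value of $\ell$, the function $m_\CJ$ is the same for all $\omega$ in one $\CJ$-face. Let $\sigma_{\CJ,v}$ be the surprisal of $B_{\CJ,v}$ given $(B_{\CJ,v'})_{v'<v}$. Put $A=1$ if $v$ is finite and $A=2d+2$ otherwise. If two lines have the same $B_{\CJ,v}$, then all their points indexed by the face are within $Ar_\CJ s_v$ of each other. Thus
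\begin{equation}\label{eq:mass}
m_\CJ(U_\omega,Ar_\CJ s_v)\ge e^{-\sigma_{\CJ,v}}.
\end{equation}
If $v$ is small let $\kappa_v=\kappa$, and if $v$ is large choose $\kappa_v<1$ so that $[\kappa_v,1)$ contains no element of $|\K^\times|_v$. We call $\omega$ \emph{light} for $\CJ$ if $s=s_v$ satisfies
\begin{equation}\label{eq:light}
m_\CJ(U_\omega,\kappa_vr_\CJ s)\le\tfrac12m_\CJ(U_\omega,Ar_\CJ s),
\end{equation}
and \emph{heavy} for $\CJ$ otherwise.

\medskip\noindent\textit{Step 2: For each value of $\ell$, the proportion of $\omega$ that are heavy for all $\CJ$ is at most $\eps/2$.}
Let $\omega,\omega'$ lie in one $\CJ$-face. The balls of radius $\kappa_vr_\CJ s_v$ about $U_\omega$ and $U_{\omega'}$ both lie inside the ball of radius $Ar_\CJ s_v$ about either point. If these two balls are disjoint, then the one with the smaller value of $m_\CJ$ satisfies \eqref{eq:light}. So if $\omega$ and $\omega'$ are both heavy for $\CJ$, the balls meet, and
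\begin{equation}\label{eq:heavy}
|f_\omega-f_{\omega'}|_v\le6\kappa r_\CJ\quad\text{($v$ small)},\qquad|f_\omega-f_{\omega'}|_v<r_\CJ\quad\text{($v$ large)}.
\end{equation}

Sort the indices into classes according to $\lfloor\log_4|f_i|_v\rfloor$ if $v$ is small, and according to $|f_i|_v$ if $v$ is large. Suppose first that one class contains a set $\CJ$ of $n$ indices. By \eqref{eq:heavy} and Lemma \ref{lem:LO}, the proportion of heavy elements in each $\CJ$-face is $O(\kappa+n^{-1/2})$.

Otherwise there are at least $2n$ classes. We can then find $i_1,\dots,i_n$ with $|f_{i_k}|_v$ strictly increasing, and with consecutive ratios at least $4$ if $v$ is small. Let $\CJ_k=\{i_1,\dots,i_k\}$. By \eqref{eq:heavy}, two heavy elements of one $\CJ_k$-face have the same coordinate $\omega_{i_k}$. Taking $k=n,n-1,\dots,1$ in turn, we see that each $\CJ_n$-face has at most one element that is heavy for every $\CJ_k$. The proportion is now at most $2^{-n}$. In both cases the claim follows from our choice of $\kappa$ and $n$.

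\medskip\noindent\textit{Step 3: Encoding $s_v$.}
Fix $\omega$, $U_\omega$ and $W_v$. For an integer $\nu\ge0$, call a possible size $s$ \emph{admissible for $(\CJ,\nu)$} if it satisfies \eqref{eq:light} and $2^{-\nu-1}<m_\CJ(U_\omega,Ar_\CJ s)\le2^{-\nu}$. If $s<s'$ are both admissible, then $As>\kappa_vs'$, since otherwise \eqref{eq:light} for $s'$ would give $m_\CJ(U_\omega,Ar_\CJ s)\le2^{-\nu-1}$. Hence there are $O_\eps(1)$ admissible sizes for each $(\CJ,\nu)$, and at most one if $v$ is large.

If $c>0$ is small enough in terms of $\eps$, we may therefore use Gibbs' inequality with the weights
\[
\pi(s)=\tfrac12\PP(s_v=s\mid s_{<v})+c\sum_{\CJ,\nu}\frac{\un_{s\text{ is admissible for }(\CJ,\nu)}}{(\nu+1)^2}.
\]
If $\omega$ is light for $\CJ$, then \eqref{eq:mass} shows that $s_v$ is admissible for some $(\CJ,\nu)$ with $\nu\le2\sigma_{\CJ,v}$. Otherwise we use the first term of $\pi$, which does not depend on $\omega$. By Step 2,
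\begin{align*}
\E_\omega H(s_v\mid U_\omega,W_v)&\le\frac\eps2H(s_v\mid s_{<v})+2\,\E_\omega\E\log\Big(1+2\sum_\CJ\sigma_{\CJ,v}\Big)+O_\eps(1)\\
&\le\frac\eps2H(s_v\mid s_{<v})+\frac\eps{2^{d+1}}\sum_\CJ\E_\omega\E\,\sigma_{\CJ,v}+O_\eps(1).
\end{align*}
By the chain rule, the sums $\sum_vH(s_v\mid s_{<v})$ and $\sum_v\E\,\sigma_{\CJ,v}$ are at most $H(\ell)$. Inserting these bounds into \eqref{eq:few-chain} proves the lemma.
\end{proof}

\section{Proof of Proposition \ref{prop:sizes}}\label{sec:sizes}

We must reduce the cost per place from $C$ to $\eps$. The following lemma is the key to this.

\begin{lem}[Predicting the size at every place]\label{lem:predict}
Let $\eps,\xi\in(0,1)$, and let $d_*$ and $p_0$ be the values of $d$ and $p_0$ given by Lemma \ref{lem:few}. There are integers $d\ge d_*$ and $c$, and a threshold $p_1\ge p_0$, with the following property. Let $\ell$ be a random line and $\CS$ a finite set of places. Then there is a random variable $\alpha$ independent of $\ell$, a uniformly distributed $\omega=\omega(\alpha)\in\{0,1\}^d$, and positive functions $\hat s_v$ of $(\ell,\alpha)$ for $v\in\CS$, such that:
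\begin{enumerate}
\item[(a)] $H(\hat s_\CS\mid U_\omega,\alpha)\le4\eps H(\ell)$;
\item[(b)] for each $v\in\CS$, with probability at least $1-4\xi$ we have $\hat s_v=s_v$ if $v$ is large, and $\log(s_v/\hat s_v)\in\{0,1,\dots,c\}$ if $v$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be given by Lemma \ref{lem:few}, and put
\[
h=H(\ell),\qquad R=C/\eps,\qquad N=\lceil\xi^{-1}e^{4R/\xi^2}\rceil,\qquad L=\lceil2N/\eps\rceil.
\]
Choose $M\ge4$ with $\hb(2/M)+(2/M)\log9\le1/(L+1)$. Let $\kappa\in(0,1)$ be small, and let $n\ge d_*$ and $p_1\ge p_0$ be large, in terms of $N$ and $\xi$. Take the block sizes given by Lemma \ref{lem:blocks} for $L$, $\xi/2$ and the constant function $n$, and let $d$ be their sum. Finally, choose an integer $c\ge3$ with $96Mde^{-c}\le\kappa$.

\medskip\noindent\textit{Step 1: Choosing a level.}
Let $\alpha_0$ consist of a random block system, a uniform $\omega\in\{0,1\}^d$ and a uniform $\theta\in[0,1)^2$, independent of each other and of $\ell$. For $0\le j\le L$, the \emph{cells of level $j$} at $v$ are the closed balls of radius $r_{j,v}s_v$ if $v$ is finite, and the half-open squares of the grid $Mdr_{j,v}s_v(\theta+\Z^2)$ if $v$ is infinite. Let $B_{j,v}$ consist of $s_v$ and the cell of level $j$ that contains
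\[
u+z\sum_{i\in\CE_{j+1}\cup\dots\cup\CE_L}\omega_if_i.
\]
If $v$ is finite, this cell also contains $U_\omega$. If $v$ is infinite, the displayed point is within $dr_{j,v}s_v$ of $U_\omega$. The two points then lie in equal or adjacent cells, and in different cells with probability at most $2/M$. In both cases Fano's inequality gives
\begin{equation}\label{eq:visible}
H(B_{j,v}\mid s_v,U_\omega,\alpha_0)\le1/(L+1).
\end{equation}

For $\CI\subseteq\CS$ let $\BB_{j,\CI}=(B_{j',v})_{j'\ge j,\,v\in\CI}$, and define
\[
g_j(\CI)=H(\BB_{j,\CI}\mid\alpha_0),\qquad\Phi_j=\max_{\CI\subseteq\CS}\big(g_j(\CI)-R|\CI|\big).
\]
Since $h\ge\Phi_0\ge\dots\ge\Phi_L\ge0$, we can fix $j\ge1$ with $\Phi_{j-1}-\Phi_j\le h/L$. Let $\CI_0$ attain $\Phi_j$, so that $|\CI_0|\le h/R$. Among the sets with $\CI_0\subseteq\CI\subseteq\CS$, choose $\CI$ to maximize $g_{j-1}(\CI)-2R|\CI|$. Then
\begin{equation}\label{eq:bounded}
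H(B_{j-1,v}\mid\BB_{j-1,\CI},\alpha_0)\le2R\qquad\text{for all }v\in\CS.
\end{equation}
Put $\Delta=g_{j-1}(\CI)-g_j(\CI_0)$. The choice of $\CI$ gives $\Delta\ge2R|\CI\setminus\CI_0|$, while the choice of $j$ gives $\Delta\le R|\CI\setminus\CI_0|+h/L$. Consequently,
\begin{equation}\label{eq:fine}
H(\BB_{j-1,\CI}\mid\BB_{j,\CI_0},\alpha_0)=\Delta\le2h/L.
\end{equation}

\medskip\noindent\textit{Step 2: Information shared by $N$ points of the line.}
Let $\omega^1,\dots,\omega^N$ have a common uniform value outside $\CE_j$, and independent uniform values on $\CE_j$. Let $k_0\in[N]$ be uniform and independent of everything else. We take $\alpha$ to consist of the block system, $\theta$, the vectors $\omega^k$ and the index $k_0$, and we put $\omega=\omega^{k_0}$. A superscript $k$ indicates that a variable is formed with $\omega^k$ in place of $\omega$. Define
\[
\Xi=(\BB^k_{j-1,\CI})_{k\in[N]}.
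\]
The variable $\BB^k_{j,\CI_0}$ is the same for all $k$, because it does not involve the coordinates in $\CE_j$. Hence \eqref{eq:visible}, \eqref{eq:fine} and Lemma \ref{lem:few} imply that
\begin{align*}
H(\Xi\mid U_\omega,\alpha)&\le H(s_{\CI_0}\mid U_\omega,\alpha)+|\CI_0|+2Nh/L\\
&\le\eps h+2Ch/R+2Nh/L\le4\eps h.
\end{align*}
We shall define each $\hat s_v$ as a function of $(\Xi,U_\omega,\alpha)$, so that (a) follows.

\medskip\noindent\textit{Step 3: The prediction.}
Fix $v\in\CS$, and write $r=r_{j-1,v}$ and $t_k=f_{\omega^k}$. Given the value of $\alpha$, call an index $k$ \emph{typical} if $H(B^k_{j-1,v}\mid\Xi)\le2R/\xi$ for this value. This notion does not involve $k_0$, and neither will the choices below. By \eqref{eq:bounded}, the index $k_0$ is typical with probability at least $1-\xi$. If no index is typical we put $\hat s_v=1$.

Otherwise choose typical indices $a,b$ with $|t_a-t_b|_v$ maximal, and let $D=(B^a_{j-1,v},B^b_{j-1,v})$. Put $A=1$ if $v$ is finite and $A=12Md$ otherwise. We claim that two lines $(u,z)$ and $(u',z')$ with the same value of $D$, and hence with the same size $s'$, satisfy
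\begin{equation}\label{eq:match}
|(u+t_kz)-(u'+t_kz')|_v\le Ars'
\end{equation}
for every typical $k$. For $k\in\{a,b\}$ this follows from the definition of the cells, even with $A/3$ in place of $A$ when $v$ is infinite. For any other typical $k$ we have $t_k=t_a+\lambda(t_b-t_a)$ with $|\lambda|_v\le1$, and the claim follows because the difference in \eqref{eq:match} is affine in $t_k$.

Call a value $D'$ of $D$ \emph{popular} if its probability given $(\Xi,\alpha)$ is at least $e^{-4R/\xi^2}$. There are at most $\xi N$ popular values. For each $\alpha$ we have $H(D\mid\Xi)\le4R/\xi$, so the true value of $D$ is unpopular with probability at most $\xi$. For each popular $D'$, fix a line $(u',z')$ that gives this value, and let $s'$ be its size. We say that $D'$ \emph{matches} $k$ if \eqref{eq:match} holds, where $(u,z)$ is the true line. We define $\hat s_v$ to be the least $s'$ among the popular values that match $k_0$, or $1$ if there are none. This is a function of $(\Xi,U_\omega,\alpha)$, and $\hat s_v\le s_v$ whenever $k_0$ is typical and $D$ is popular.

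\medskip\noindent\textit{Step 4: The prediction is rarely too small.}
By Lemma \ref{lem:blocks}, with probability at least $1-\xi/2$ the block $\CE_j$ contains $n$ indices with $|f_i|_v\ge r$. In that case Lemma \ref{lem:LO} shows that, outside an event of probability $O(N^2(\kappa+p_1^{-1}+n^{-1/2}))\le\xi/2$, all pairs $k\ne k'$ satisfy
\begin{equation}\label{eq:separated}
|t_k-t_{k'}|_v>\kappa r\quad\text{($v$ small)},\qquad|t_k-t_{k'}|_v\ge r\quad\text{($v$ large)}.
\end{equation}

Assume \eqref{eq:separated}. Call a popular $D'$ \emph{misleading} if $s'<e^{-c}s_v$ when $v$ is small, or if $s'<s_v$ when $v$ is large. Suppose that a misleading value matches two different indices $k,k'$, and subtract the two instances of \eqref{eq:match}. If $v$ is large, then $|z-z'|_v=s_v$ and
\[
|t_k-t_{k'}|_v\le rs'/s_v<r.
\]
If $v$ is small, then $|z-z'|_v\ge s_v/4$ and
\[
|t_k-t_{k'}|_v\le8Ars'/s_v\le\kappa r.
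\]
Both conclusions contradict \eqref{eq:separated}. So each misleading value matches at most one index, and the probability that one of them matches $k_0$ is at most $\xi$. We have now excluded four events, each of probability at most $\xi$, and outside them the conclusion of (b) holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sizes}]
Let $C_0$ be the constant of Lemma \ref{lem:few}. Choose $T\ge C_0/\eps$ so large that $\hb(t)\le\eps+\eps Tt$ for $0\le t\le1$. Then choose $\xi\in(0,1/10)$ with $\hb(5\xi)+5\xi T\le\eps$, and take $d,c,p_1$ from Lemma \ref{lem:predict}.

For large $v\in\CV$ put $y_v=\log|z|_v$ and $\rho_v=1/|\CV|$. For small $v\in\CV$ put $\rho_v=\lceil2c/\xi\rceil$, and partition $\Z$ into runs of $\rho_v$ consecutive integers. By averaging over translations, we can arrange that $\log s_v$ is within distance $c$ of a run other than its own with probability at most $\xi$. Let $y_v$ be the least element of the run containing $\log s_v$. Then $|\log|z|_v-y_v|\le\rho_v$ for all $v\in\CV$, and
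\[
\sum_{v\in\CV}w_v\rho_v\le1+(1+p_1)\lceil2c/\xi\rceil.
\]

Let $\CS\subseteq\CV$ and $h=H(\ell)$. Lemma \ref{lem:predict} provides $\alpha$ and $\hat s_\CS$ such that, for each $v\in\CS$, the variable $y_v$ equals a function of $\hat s_v$ with probability at least $1-5\xi$. Order $\CS$, and let $\CI$ be the random set of those $v\in\CS$ for which the surprisal of $y_v$ given $y_{<v}$ exceeds $T$. Then $\E|\CI|\le h/T$, so
\[
H(\CI)\le\sum_{v\in\CS}\hb\big(\PP(v\in\CI)\big)\le\eps|\CS|+\eps h.
\]
The set $\CI$ is a function of $z$ alone. Applying Lemma \ref{lem:few} to the law of $\ell$ given each value of $\CI$, we obtain
\[
H(y_\CI\mid U_\omega,\alpha,\CI)\le\eps h+C_0\E|\CI|\le2\eps h.
\]
If $v\notin\CI$, then $y_v$ belongs to a set of at most $e^T$ values determined by $y_{<v}$. Fano's inequality therefore gives
\[
H(y_v\mid\CI,y_\CI,\hat s_\CS,y_{<v})\le\hb(5\xi)+5\xi T\le\eps\qquad(v\in\CS).
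\]
Together with Lemma \ref{lem:predict}(a), these three bounds show that
\[
\E_\omega H(y_\CS\mid U_\omega)=H(y_\CS\mid U_\omega,\alpha)\le7\eps h+2\eps|\CS|.
\]
We finish by replacing $\eps$ with $\eps/7$.
\end{proof}

\section{Proof of Proposition \ref{prop:rare}}\label{sec:rare}

We shall round each coordinate so as to record its large deviations but ignore a light tail. For a related inequality in which no rounding is needed, see \cite[Lemma 2.1]{ZZW}.

\begin{dfn}[Rounding]\label{dfn:round}
Let $X$ be a real random variable taking finitely many values, and let $\delta\in(0,1/4)$. By averaging, choose $\theta$ such that $X$ is within distance $\delta$ of $\theta+\Z$ with probability at most $2\delta$. Let $n=\lfloor X-\theta\rfloor$, and let $m\in\Z$ be a median of $n$. Let $y$ be the least element of $\{2,4,8,\dots\}$ with
\[
\PP(|n-m|\ge y)\ge y^{-2},
\]
or $y=\infty$ if there is none. We call $E=\{|n-m|\ge y\}$ the \emph{deviation event} and $\theta+m$ the \emph{centre}. The \emph{$(1,\delta)$-rounding} of $X$ is the variable $\hat X$ equal to $\theta+n$ on $E$, and to the centre otherwise. The \emph{$(T,\delta)$-rounding} of $X$ is $T$ times the $(1,\delta)$-rounding of $X/T$.
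\end{dfn}

Every $(T,\delta)$-rounding satisfies
\begin{equation}\label{eq:tail}
\PP(|X-\hat X|\ge t)\le16T^2/t^2\qquad(t>0).
\end{equation}
To see this, we may assume that $T=1$ and $t\ge4$. Let $y'\ge t/4$ be the largest power of $2$ not exceeding $t-1$. The event in \eqref{eq:tail} implies that $y'\le|n-m|<y$, so the bound follows from the minimality of $y$.

\begin{lem}[Reading a rounded variable through noise]\label{lem:round}
For every $\eps\in(0,1)$ and $\Theta\ge1$ there is $\delta\in(0,1/4)$ with the following property. Let $\hat X$ be a $(T,\delta)$-rounding of $X$. Let $W$ be independent of $X$, let $\beta\ge0$, and suppose that
\[
\PP(|W|>\delta T)\le\delta\qquad\text{and}\qquad\PP(|W|\ge t)\le\beta+\Theta T^2/t^2\quad(t>0).
\]
Then $H(\hat X\mid X+W)\le\eps H(\hat X)+\beta$.
\end{lem}

\begin{proof}
We may assume that $T=1$, and that $y<\infty$ since otherwise $\hat X$ is constant. Let $a=\PP(E)\ge y^{-2}$. The variable $\hat X$ determines whether $E$ holds, and since $m$ is a median, it has no atom of mass greater than $\max\{1/2,1-a\}$. Therefore
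\begin{equation}\label{eq:lower}
H(\hat X)\ge a\log(1/a)\qquad\text{and}\qquad H(\hat X)\ge\min\{a,\log2\}\ge y^{-2}.
\end{equation}
Let $G$ be the event $|W|>\delta$, which is independent of $X$. Choose $y_0\ge16$ with $71\Theta/\log(y_0^2/4)\le\eps/2$.

\medskip\noindent\textit{Case 1: $y\le y_0$.}
If $G$ fails, then $\lfloor X+W-\theta\rfloor$ differs from $n$ by at most $1$, and it equals $n$ unless $X$ is within $\delta$ of $\theta+\Z$. Conditioning on $\un_G$ and using Fano's inequality, we get
\[
H(\hat X\mid X+W)\le\hb(\delta)+\delta H(\hat X)+\hb(2\delta)+2\delta\log3.
\]
As $H(\hat X)\ge y_0^{-2}$, this is at most $\eps H(\hat X)$ when $\delta$ is small enough.

\medskip\noindent\textit{Case 2: $y>y_0$.}
The minimality of $y$ gives $a\le\PP(|n-m|\ge y/2)<4y^{-2}\le4a$. Let $F$ be the event $|X+W-\theta-m|\ge3y/4$. It implies that $|n-m|\ge y/2$ or $|W|\ge y/8$, so
\[
\PP(F)\le4a+\beta+64\Theta y^{-2}\le\beta+68\Theta a.
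\]
Let $J$ equal $0$ outside $E$, $1$ on $E\setminus G$, and $2$ on $E\cap G$. The event $J=1$ implies $F$, and $\PP(J=2)\le a\delta$. By \eqref{eq:lower},
\[
H(J\mid X+W)\le\PP(F)+\hb(a\delta)\le\PP(F)+\delta H(\hat X)+a.
\]
If $J=0$, then $\hat X$ is known. If $J=1$, then it has at most three possible values given $X+W$. Its law given $J=2$ is its law given $E$, by independence. Hence
\[
H(\hat X\mid J,X+W)\le a\log3+a\delta H(\hat X\mid E)\le a\log3+\delta H(\hat X).
\]
Altogether $H(\hat X\mid X+W)\le\beta+71\Theta a+2\delta H(\hat X)$. Since $a\le H(\hat X)/\log(y_0^2/4)$ by \eqref{eq:lower}, the lemma follows if $\delta\le\eps/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rare}]
Let $\delta_2$ be given by Lemma \ref{lem:round} for $\Theta=16$, and put $M=4\delta_2^{-3/2}$. Let $\delta_1$ be given by the same lemma for $\Theta=64M^2$. Put $T_1=1/\delta_1$ and $T_2=MT_1$, and choose $\eta$ with $\sqrt\eta\le\min\{\delta_1,\eps,e^{-1/\eps}\}$.

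Order $\CV$. We define $\hat X_v$ to be a $(T_1,\delta_1)$-rounding of $X_v$ for its conditional law given $\hat X_{<v}$. Similarly, $\hat Z_v$ is a $(T_2,\delta_2)$-rounding of $Z_v$ for its conditional law given $(Y,\hat Z_{<v})$. The definition of $\hat Z$ does not involve $X$, and \eqref{eq:tail} gives $\E|Z_v-\hat Z_v|\le8T_2$.

Fix $v$, and condition on values of $\hat X_{<v}$ and $(Y,\hat Z_{<v})$. The variables $X_v$ and $Z_v$ remain independent. We write $\PP'$ and $H'$ for conditional probability and entropy. By \eqref{eq:tail} and the choice of $M$, Lemma \ref{lem:round} applies to $Z_v$ with $W=X_v-\hat X_v$ and $\beta=0$. Thus
\begin{equation}\label{eq:readZ}
H'(\hat Z_v\mid X_v+Z_v,\hat X_v)\le\eps H'(\hat Z_v).
\end{equation}

Call the value of $(Y,\hat Z_{<v})$ \emph{calm} if $W:=Z_v-m_v(Y)$ satisfies $\PP'(|W|>1)\le\sqrt\eta$. Suppose that this is so. Then the median interval of length $T_2$ in the rounding of $Z_v$ meets $[m_v(Y)-1,m_v(Y)+1]$. It follows that the centre is within $2T_2$ of $m_v(Y)$, and that the deviation event has probability $\beta\le\sqrt\eta$. In particular $\beta\le\eps\beta\log(1/\beta)\le\eps H'(\hat Z_v)$. By \eqref{eq:tail} we also have $\PP'(|W|\ge t)\le\beta+64T_2^2/t^2$ for all $t>0$. So Lemma \ref{lem:round} applies to $X_v$ with this $W$, and gives
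\begin{equation}\label{eq:readX}
H'(\hat X_v\mid X_v+Z_v)\le\eps H'(\hat X_v)+\eps H'(\hat Z_v).
\end{equation}
For values that are not calm, we bound the left side of \eqref{eq:readX} by $H'(\hat X_v)$. By Markov's inequality they have total probability at most $\sqrt\eta\le\eps$, and $(Y,\hat Z_{<v})$ is independent of $\hat X_{<v}$. Averaging and adding \eqref{eq:readZ}, we conclude that
\[
H(\hat X_v,\hat Z_v\mid X+Z,Y,\hat X_{<v},\hat Z_{<v})\le2\eps H(\hat X_v\mid\hat X_{<v})+2\eps H(\hat Z_v\mid Y,\hat Z_{<v}).
\]
Summing over $v$ proves the proposition with $2\eps$ in place of $\eps$.
\end{proof}

Only Proposition \ref{prop:height} now remains.

\section{Proof of Proposition \ref{prop:height}}\label{sec:height}

We compare the entropy of a walk with that of its endpoints. Roche-Newton and Zhelezov \cite{RZ} count paths in a similar way using the Subspace Theorem; here the product formula will suffice.

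Fix a possible value $a_0$ of $z$, and let $\CT$ be the set of numbers $(a-a')/a_0$, where $a,a'$ are possible values of $z$. Write $\log^+=\max\{\log,0\}$. The product formula shows that $\sum_vw_v|\log|b|_v|=2\sum_vw_v\log^+|b|_v$ for all $b\in\K^\times$. So our hypothesis and the triangle inequality give
\begin{equation}\label{eq:heightb}
\sum_vw_v\big|\log|b|_v\big|\le C_1:=2C+2\qquad\text{for all }b\in\CT\setminus\{0\}.
\end{equation}
Put $L=\lceil2/\eps\rceil$ and $G=\log L+2LC_1+1$.

\medskip\noindent\textit{Step 1: Shifts that are linearly independent over $\CT$.}
Take a random block system $\CE_0,\dots,\CE_L$. Let $\omega^0$ be uniform, and for $1\le j\le L$ obtain $\omega^j$ from $\omega^{j-1}$ by resampling the coordinates in $\CE_j$. Each $\omega^j$ is uniform. Put $t_j=f_{\omega^j}$ and $\tau_j=t_j-t_{j-1}$. We call an infinite place $v$ \emph{good for $j$} if
\[
|\tau_j|_v>e^GD_{j-1}r_{j-1,v}.
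\]
We choose the block sizes, and hence $d$, by applying Lemma \ref{lem:blocks} with $\xi=\eps/(8L)$ and with $n(D)$ a large constant multiple of $(e^GDL/\eps)^2$. Lemma \ref{lem:LO}(a) then shows that a given $v$ fails to be good for a given $j$ with probability at most $\eps/(4L)$. By Markov's inequality, with probability at least $1-\eps/2$ the places that are good for $j$ have total weight at least $1/2$ for every $j$. We call such an outcome \emph{favourable}.

We claim that, for a favourable outcome,
\begin{equation}\label{eq:independent}
\sum_{j=1}^L\tau_jb_j=0\ \text{ with }b_1,\dots,b_L\in\CT\qquad\Longrightarrow\qquad b_1=\dots=b_L=0.
\end{equation}
If not, let $j$ be the largest index with $b_j\ne0$, and let $v$ be good for $j$. Since $|\tau_k|_v\le D_{j-1}r_{j-1,v}$ for $k<j$, we have $e^G|b_j|_v<\sum_{k<j}|b_k|_v$, and so
\[
G\le\log L+\sum_{k\le j,\ b_k\ne0}\big|\log|b_k|_v\big|.
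\]
Averaging over these places with the weights $w_v$ and using \eqref{eq:heightb}, we get $G\le\log L+2LC_1$. This contradicts the choice of $G$.

\medskip\noindent\textit{Step 2: The walk.}
Fix a favourable outcome. We construct random lines $\ell_j=(u_j,z_j)$ for $0\le j\le L+1$, starting from $\ell_0=\ell$. Given $\ell_0,\dots,\ell_j$, we sample $\ell_{j+1}$ from the law of $\ell$ conditioned on the event $u+t_jz=u_j+t_jz_j$. Every $\ell_j$ has the same law as $\ell$, and the chain rule gives
\[
H(\ell_1,\dots,\ell_{L+1}\mid\ell_0)=\sum_{j=0}^LH(\ell\mid U_{\omega^j}).
\]
On the other hand, $u_{j+1}-u_j=t_j(z_j-z_{j+1})$, and summing over $j$ yields
\[
u_{L+1}-u_0=t_0z_0-t_Lz_{L+1}+\sum_{j=1}^L\tau_jz_j.
\]
By \eqref{eq:independent}, the lines $\ell_0$ and $\ell_{L+1}$ determine $z_1,\dots,z_L$, and therefore the whole walk. Thus $\sum_{j=0}^LH(\ell\mid U_{\omega^j})\le H(\ell)$.

For an outcome that is not favourable, the same sum is at most $(L+1)H(\ell)$. Taking the mean over all outcomes, we find that
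\[
\E_\omega H(\ell\mid U_\omega)\le\Big(\frac1{L+1}+\frac\eps2\Big)H(\ell)\le\eps H(\ell).
\]
This proves Proposition \ref{prop:height}, and with it Theorem \ref{thm:main}.\qed

\section{Concluding remarks}

The number $d$ in Theorem \ref{thm:main} must tend to infinity as $\eps\to0$. Indeed, Roche-Newton, Schildkraut and Warren \cite{RSW} show that for every $d$ there are $c>0$ and arbitrarily large sets $\CP\subset\R$ with $|\CP\CP+d\CP|\le|\CP|^{2-c}$, where $d\CP$ is the $d$-fold sumset. Taking $f_1=\dots=f_d=1$ and $\CB=\CP\setminus\{0\}$ gives $|(\CP+\CQ)\CB|\le(d+1)|\CP|^{2-c}$. Our proof gives an effective value of $d$, which we have not tried to optimize. The $\eps$ in Theorem \ref{thm:cubes} cannot be removed either, since the $n\times n$ multiplication table has $o(n^2)$ distinct entries.

Propositions \ref{prop:sizes} and \ref{prop:height} hold for an arbitrary random line. The independence of $x$ and $z$ enters only through Proposition \ref{prop:rare}, and it cannot be dispensed with. For example, if $u$ and $z$ are independent and uniform in $\{1,\dots,n\}$ and all the $f_i$ equal $1$, then a point reveals only about half of the entropy of the line when $n$ is large. The missing entropy is carried by primes that rarely divide $z$.

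Finally, the argument needs a single cube $\CQ$ with $\CP+\CQ\subseteq\CA$ for a set $\CP$ of size nearly $|\CA|$. A bound $|\CA+\CA|\le|\CA|^{2-\delta}$ with $\delta$ small does not provide one, and by \cite{BSSZ} it does not imply \eqref{eq:goal} over $\R$. In particular, we make no claim here about the sum-product conjecture for arbitrary sets of integers.

\end{document}
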